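# Lantern embeddings, symmetric product orbifolds and the failure of Weyl laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that no closed symplectic manifold of dimension at least eight carries sub-additive spectral invariants satisfying the Weyl law. The proof uses no Floer theory; it rests on a volume-filling embedding of toric domains built from the lantern relation. For the spectral invariants of symmetric product orbifolds, we prove that the Weyl law fails in every dimension at least four, whatever the bulk parameters and classes. This answers negatively the question of Mak, Seyfaddini and Smith on extending their strategy beyond surfaces.

## 1. Introduction

### 1.1 Overview

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and write $\langle H\rangle$ for the average of $H$ over $[0,1]\times M$. Spectral invariants $c_k$ satisfy the *Weyl law* if $c_k(H)/k\to\langle H\rangle$ for all $H$. Versions of this law hold on surfaces, where they yield the smooth closing lemma [CGHMSS, CPZ, EH].

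Mak, Seyfaddini and Smith [MSS2] proved that the Weyl law holds on $M$ if the orbifold quantum cohomologies of $\mathrm{Sym}^k(M)$ contain rank one idempotents of valuation $o(k)$. They obtained such idempotents on $S^2$ from Lagrangian links, and asked for suitable links in higher dimensions.

The known obstructions concern special cases. Herman's examples [Her] require an irrational symplectic form, and [MSS2] excludes zero bulk on $S^2$ and links of product tori in $S^2\times S^2$. We prove two results valid on all manifolds.

1. If $\dim M\ge 8$, no sub-additive spectral invariants satisfy the Weyl law, however they are constructed.
2. If $\dim M\ge4$, no invariants coming from $\mathrm{Sym}^k(M)$ satisfy it, whether or not they are sub-additive.

We do not know whether (1) holds in dimensions four and six, or without sub-additivity. The closing lemma itself remains open.

### 1.2 Sub-additive spectral invariants

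Consider functions $c:C^\infty([0,1]\times M)\to\mathbb R$ with the following properties.

* **(S1)** $c(H)-c(G)\le\int_0^1\max(H_t-G_t)\,dt$.
* **(S2)** $c(H)=c(G)$ if $\langle H\rangle=\langle G\rangle$ and $H,G$ define the same element of $\widetilde{\mathrm{Ham}}(M)$.
* **(S3)** $c(H\#G)\le c(H)+c(G)$.

For autonomous $H$, the homogenization $\zeta(H)=\lim_m c(mH)/m$ exists and is at most $c(H)$. We call $c$ *admissible* if moreover:

* **(S4)** $\zeta$ vanishes on all autonomous Hamiltonians supported in some non-empty open set.

The open set may depend on $c$ and be arbitrarily small. If $c_k$ is a sub-additive spectral invariant as in [MSS2, §2.2], then $c_k/k$ is admissible by Lemma 2.1. For invariants of a Lagrangian link, (S4) follows from Lagrangian control.

Let $B(a)$ denote the ball of capacity $a$ in a fixed small Darboux chart.

**Theorem 1.1.** *Suppose $\dim M\ge8$. For each $N$ there is a constant $C_N$ such that*
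$$|\zeta(H)|\le C_N\,a^N\max|H|$$
*for every admissible $c$ and every autonomous $H$ supported in $B(a)$.*

*Consequently there are an autonomous $H_0$ and $\epsilon_0>0$ with $c(H_0)\ge\zeta(H_0)\ge\langle H_0\rangle+\epsilon_0$ for every admissible $c$. Thus neither sub-additive spectral invariants nor their homogenizations satisfy the Weyl law on $M$.*

### 1.3 Symmetric products

Now assume that $[\omega]$ is rational, as in [MSS1, MSS2]. A *bulk* $\mathfrak b$ is a combination of fundamental classes of non-trivial sectors of $\mathrm{Sym}^k(M)$, with coefficients of positive valuation. Each non-zero $x\in QH_{orb}(\mathrm{Sym}^k(M);\mathfrak b)$ gives a spectral invariant $c_k(x,\cdot)$ on $M$.

**Theorem 1.2.** *Suppose $\dim M\ge4$. There is $a_0>0$ such that, for all $k,\mathfrak b,x$ and all $H$ supported in $B(a)$ with $a\le a_0$,*
$$|c_k(x,H)-c_k(x,0)|\le 2ka .$$

Since $\langle H\rangle$ can be arbitrarily large, no sequence $c_k(x_k,\cdot)$ satisfies the Weyl law. The homogenized invariants all vanish on $B(a_0)$.

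The hypothesis of the criterion in [MSS2] also fails by a definite margin. Fix a compatible almost complex structure $J$, a closed form $\nu$ representing $c_1(M)$, and $C>0$ with $\nu(\xi,J\xi)\le C\,\omega(\xi,J\xi)$ for all $\xi$.

**Proposition 1.3.** *If $n\ge2$, every idempotent $e\in QH_{orb}(\mathrm{Sym}^k(M);\mathfrak b)$ generating a rank one ideal has $\operatorname{val}(e)\le-nk/C$.*

Under the assumptions on Lagrangian Floer theory made in [MSS2, §3], a non-degenerate critical point of the disc potential of a link gives such an $e$, with $\operatorname{val}(e)\ge-\operatorname{val}(\det\mathrm{Hess})$. So the valuation of the Hessian is at least $nk/C$, and the links sought there do not exist when $n\ge2$.

### 1.4 Structure of the paper

Section 2 turns an admissible $c$ into measures on the moment orthant. Section 3 fills one toric domain with two others. Section 4 shows that the resulting inequality forces the measures to be very small near the coordinate hyperplanes.

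The mechanism is as follows. The measures have a deficit along these hyperplanes, and splitting a domain in two creates one extra deficient layer. Each disc factor in which the lantern relation is used removes half a layer. Two factors break even and a third gives a gain, whence the dimension $2(3+1)$. In dimension four such a gain is obstructed by the Ruelle invariant [Hut1]. Hamiltonian maps of a fibre are used to redistribute the area of a base, in a different way, in the recent solution of the higher-dimensional ball packing problem [OAI].

Section 5 is independent of Sections 2–4. It exploits the sign of the genus term in the index formula, which Hutchings [Hut2] points to as the difficulty in higher dimensions.

## 2. From spectral invariants to measures

### 2.1 Two displacement arguments

*We verify (S4) for spectral invariants, and show that commuting summands can be moved independently.*

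Recall that $\mathrm{Spec}_k(H)$ consists of the actions of capped collections of orbits of total period $k$, translated by a countable group. Call $H$ non-degenerate if all its orbits of period at most $k$ are. The next argument is Ostrover's [Ost].

**Lemma 2.1.** *Suppose $c_k/k$ satisfies (S1)–(S3), and $c_k(H)\in\mathrm{Spec}_k(H)$ for non-degenerate $H$. Then $c_k/k$ is admissible.*

*Proof.* Choose a non-degenerate $G$ and a ball $V$ with $\varphi_G^j(V)\cap V=\emptyset$ for $1\le j\le k$. Let $H$ be autonomous and supported in $V$. The map $\varphi_G\varphi_{sH}$ has no point of period at most $k$ in $V$. Hence the concatenation of $sH$ and $G$ is non-degenerate, and its spectrum is countable and independent of $s\in\mathbb R$. So $c_k$ is constant on this family.

By (S2) and (S3), $c_k(sH)$ is bounded above. Thus $\zeta(\pm H)\le0$, while $\zeta(H)+\zeta(-H)\ge0$. ∎

The following form of Sikorav's trick is a variant of a claim in [MSS2, §2.2].

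**Lemma 2.2.** *Let $h_1,\dots,h_p$ be Poisson commuting autonomous Hamiltonians. Let $\psi_i\in\mathrm{Ham}(M)$ be such that the $h_i\circ\psi_i^{-1}$ also commute. Then $\zeta(\sum h_i)=\zeta(\sum h_i\circ\psi_i^{-1})$.*

*Proof.* The two sums have the same average. Their time-$m$ flows are $\prod\tilde\varphi_{h_i}^m$ and $\prod\tilde\psi_i\tilde\varphi_{h_i}^m\tilde\psi_i^{-1}$, whose Hofer distance in $\widetilde{\mathrm{Ham}}$ is at most $2\sum\|\tilde\psi_i\|$. Apply (S1) and (S2), divide by $m$, and let $m\to\infty$. ∎

### 2.2 Toric measures

*We linearize $\zeta$ on toric functions and record the constraints on the resulting measures.*

Put $I_j=\pi|z_j|^2$. After rescaling $\omega$, we may assume that our chart contains $\mathcal U=\{I_j<1000\ \forall j\}$, and that some $\tau\in\mathrm{Ham}(M)$ displaces $\mathcal U$. All the isotopies below are cut off inside $\mathcal U$. Let $Q=[0,200)^n$, and regard elements of $C_c^\infty(Q)$ as functions on $M$.

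Let $c$ be admissible. On $C_c^\infty(Q)$ the functional $\zeta$ is sublinear, and $\zeta(h)\le\max h$. Given $h_0$, the Hahn–Banach theorem provides a linear $\rho\le\zeta$ with $\rho(h_0)=\zeta(h_0)$. This $\rho$ is a positive measure on $Q$ of mass at most one.

Suppose that $h_i,h\in C_c^\infty(Q)$, and that the functions $h_i\circ\psi_i^{-1}$ have disjoint supports in $\mathcal U$ and sum to at most $h$. Then
$$\sum\rho(h_i)\le\rho(h).\tag{2.1}$$
Indeed, Lemma 2.2 and monotonicity give
$$\zeta\Big(\sum h_i-h\Big)=\zeta\Big(\sum h_i\circ\psi_i^{-1}-h\circ\tau^{-1}\Big)\le\zeta(h-h\circ\tau^{-1})=\zeta(0)=0 .$$

**Proposition 2.3.** *The measure $\rho$ has the following properties, whenever the sets involved lie in $Q$.*

* **(M0)** *$\rho([0,\varepsilon]^n)=0$ for some $\varepsilon>0$.*
* **(M1)** *$\rho$ is invariant under permutations of the coordinates.*
* **(M2)** *$\rho([0,s]\times S)+\rho([0,s']\times S)\le\rho([0,s+s']\times S)$ for every Borel set $S$.*
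* **(M3)** *The shear $I_3\mapsto I_3+I_2-I_1$, from $\{I_3>I_1\}$ to $\{I_3>I_2\}$, preserves $\rho$.*

*Proof.* A small polydisc can be moved into the open set of (S4), which gives (M0). Transpositions are realized by paths in $U(2)$, which gives (M1). For (M2), move closed discs of areas $s,s'$ disjointly into a disc of slightly larger area than $s+s'$, and apply (2.1).

The shear is Chekanov's [Che]. The symplectic change of coordinates
$$(z_1,z_2,z_3)\mapsto\big(z_1z_3/|z_3|,\ z_2,\ z_3\sqrt{1-|z_1/z_3|^2}\big)$$
identifies $\{I_3>I_1\}$ with $\mathbb C^2\times\mathbb C^*$, with actions $(I_1,I_2,I_3-I_1)$. Exchange the first two new coordinates by a path in $U(2)$. In the old actions this realizes $(I_1,I_2,I_3)\mapsto(I_2,I_1,I_3+I_2-I_1)$ on any compact set. Now use (2.1) in both directions, together with (M1). ∎

## 3. The lantern embedding

### 3.1 A relation between twist maps

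*We realize the lantern relation by integrable maps of a disc, up to an arbitrarily small Hofer error.*

On the open disc $D$ of area $L$, with $x=\pi|z|^2$, set
$$r_L=L-x,\qquad t_L=\frac{(L-x)^2}{2L}.$$
Note that $\int_0^L r_L\,dx=3\int_0^Lt_L\,dx$. We use the standard fact that the group of compactly supported area-preserving diffeomorphisms of $D$ is contractible and equals $\mathrm{Ham}_c(D)$.

**Lemma 3.1.** *For every $\eta>0$ there are $\psi,\psi'\in\mathrm{Ham}_c(D)$, $F,F'\in C_c^\infty(D)$ and $E\in C_c^\infty(S^1\times D)$ such that $\varphi_F\varphi_{F'}=\varphi_E$ and*
$$|F+t_L\circ\psi|<\eta,\qquad|F'-(r_L-t_L)\circ\psi'|<\eta,\qquad|E-t_L|<\eta .$$

*Proof.* By scaling, take $L=1/2$. The pillowcase $\mathcal P=(\mathbb R^2/\mathbb Z^2)/\pm1$ has area $1/2$. At its four cone points use the polar charts $(\varrho,\vartheta)\mapsto(\varrho/\sqrt2,2\vartheta)$. These preserve area and commute with dilations, and they make $\mathcal P$ a smooth symplectic sphere. Call the image of the origin $\infty$. Identify $\mathcal P\setminus\infty$ with $D$ so that $r_L$ is the radial area coordinate near $\infty$.

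Let $w_1=(1,0)$, $w_2=(0,1)$, $w_3=(1,1)$ and $T_i(p)=p+2\det(w_i,p)w_i$. These maps fix the cone points, and
$$T_1T_2T_3=\begin{pmatrix}1&2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-2&1\end{pmatrix}\begin{pmatrix}-1&2\\-2&3\end{pmatrix}=-\mathrm{Id},$$
which is the identity of $\mathcal P$.

Let $v_i\in[0,\frac12]$ be the distance from $\det(w_i,\cdot)$ to $\mathbb Z$. Each of its two extreme levels is a segment joining two cone points, and $\{v_i<s\}$ is a disc of area $s$ containing $\infty$. For the appropriate orientation of $\mathcal P$, the map $T_i$ is the time-one map of $v_i^2$ on $\{v_i<\frac12\}$, and of $(\frac12-v_i)^2$ on $\{v_i>0\}$.

*Smoothing.* Fix $0<\delta\ll\eta\ll1$. Let $\chi$ vanish within distance $\delta$ of the cone points and equal one beyond distance $2\delta$, and take it to be the dilate of a fixed radial cut-off. Define $\tilde T_i\in\mathrm{Ham}_c(D)$ to be:

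* the time-one map of $\chi v_i^2$ on $N_i=\{v_i<\eta\}$;
* the time-one map of $\chi(\frac12-v_i)^2$ on $N_i'=\{v_i>\frac12-\eta\}$;
* $T_i$ elsewhere.

It differs from $T_i$ only within distance $O(\delta)$ of the cone points, where it is the dilate of a fixed map.

Thus $\tilde T_1\tilde T_2\tilde T_3$ is supported in four small discs. On each it is the dilate of a fixed area-preserving map which is the identity near the centre. At the three finite cone points it is therefore generated by a Hamiltonian of size $O(\delta^2)$. At $\infty$ it is, up to an error of the same kind, the $j$-th power of a Dehn twist about $\infty$, with $j$ independent of $\delta$ and $\eta$. This twist is $\varphi_{\hat r}$ for a radial $\hat r\in C_c^\infty(D)$ with $\hat r-r_L=O(\delta^2)$.

*Comparison with radial maps.* Choose $\psi_i\in\mathrm{Ham}_c(D)$ with $x\circ\psi_i=\frac12-v_i$ on $\{\frac\eta2\le v_i\le\frac12-\frac\eta2\}$. Let $\hat t$ be $t_L$ cut off in $\{r_L<\eta/2\}$, and let $\Phi_i$ be the time-one map of $\hat t\circ\psi_i$. Then $\Phi_i=\tilde T_i$ outside $N_i\cup N_i'$.

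Since $t_L=x^2-x+\frac14$ and $x$ generates a loop, $\Phi_i|_{N_i'}$ is also the time-one map of $(x\circ\psi_i)^2$. So on each of $N_i,N_i'$, the maps $\Phi_i$ and $\tilde T_i$ are generated by functions with values in $[0,\eta^2]$ which agree near the boundary. Hence $\Phi_i^{-1}\tilde T_i$ is generated by a Hamiltonian of size at most $\eta^2$.

Altogether,
$$\Phi_1\Phi_2\Phi_3=\varphi_{\hat r}^{\,j}\,\varphi_K,\qquad \max|K|=O(\eta^2).$$
Apply the Calabi homomorphism and let $\eta\to0$. This gives $3\int t_L=j\int r_L$, so $j=1$.

Choose $\delta$ so small that $\psi_1$ is the identity on the support of $\varphi_{\hat r}$. Then $F=-\hat t\circ\psi_2$ and $F'=(\hat r-\hat t)\circ\psi_1$ satisfy
$$\varphi_F\varphi_{F'}=\Phi_2^{-1}\Phi_1^{-1}\varphi_{\hat r}=\Phi_3\varphi_K^{-1}.$$
Conjugate by $\psi_3$, and reparametrize the error term to vanish near integer times. ∎

### 3.2 Filling one toric domain with two

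*We suspend the relation to obtain a further constraint on $\rho$.*

From now until Section 5, $n\ge4$.

**Proposition 3.2.** *Let $L_1,L_2,L_3\in(0,1]$ and $\kappa_1,\kappa_2\in[10,20]$. Put $P=\{I_j<L_j,\ j=1,2,3\}$, $\mathbf t=\sum_{j\le3}t_{L_j}(I_j)$ and $\mathbf r=\sum_{j\le 3}r_{L_j}(I_j)$. Then*
$$\rho\big(P\cap\{I_4<\kappa_1-\mathbf t\}\big)+\rho\big(P\cap\{I_4<\kappa_2+\mathbf r-\mathbf t\}\big)\le\rho\big(P\cap\{I_4\le\kappa_1+\kappa_2+\mathbf t\}\big).\tag{M4}$$

*Proof.* The maps below act trivially on $z_5,\dots,z_n$, which we suppress. Apply Lemma 3.1 in each of the first three factors, and write $F,F',E$ for the sums of the resulting functions. On the fourth factor use $s=I_4$ and the angle $\theta\in\mathbb R/\mathbb Z$. For a positive function $A_\theta$ on $P$, write $U(A)=\{s<A_\theta\}$.

Maps of the first three factors carry the two domains on the left into $U(\kappa_1+F+3\eta)$ and $U(\kappa_2+F'+3\eta)$.

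Put $\kappa=\kappa_1+\kappa_2$. Divide the circle into an arc $J_2$ followed by an arc $J_1$, with $|J_i|=\kappa_i/\kappa$. Choose bump functions $0\le\beta_i\le4$ of integral one supported in $J_i$. For $|\alpha|\le3$ the regions
$$\Omega_i(\alpha)=\{\theta\in J_i,\ 0<s<\kappa+\beta_i(\theta)\alpha\}$$
are nested discs of area $\kappa_i+\alpha$. So some Hamiltonian map of the plane takes the round disc of area $\kappa_i+\alpha$ into $\Omega_i(\alpha+\eta)$ for all $|\alpha|\le2$. (It suffices to arrange this for a fine finite set of $\alpha$; see [Sch, §3.1].)

Our two domains now lie disjointly in $U(\kappa'+H)$, where $\kappa'=\kappa+16\eta$ and $H=\beta_1F+\beta_2F'$. In each disc factor, $\varphi_H=\varphi_E$.

Consider the loop $g_\theta=\varphi_H^\theta(\varphi_E^\theta)^{-1}$. In each factor its Hamiltonian is bounded by $3$, and we can contract it through loops obeying the same bound. To do so, first conjugate by dilations of ratio $u\in[u_0,1]$, which multiplies the Hamiltonian by $u^2$. Then follow the $u_0$-dilate of any fixed contraction, with $u_0$ small.

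Let $g^u$ be the product of these three families of loops, with Hamiltonians $K^u$, so that $|K^u|\le9$. For the appropriate orientation of $\theta$, the suspensions
$$(p,\theta,s)\mapsto\big(g^u_\theta p,\ \theta,\ s+K^u_\theta(g^u_\theta p)\big)$$
form a Hamiltonian isotopy. It is generated by the Hamiltonian of $u\mapsto g^u_\theta$. It carries $\{s=\kappa'+E\}$ to $\{s=\kappa'+H\}$ through the hypersurfaces $\{s=\kappa'+K^u+E\circ(g^u)^{-1}\}$, all of which lie in $8<s<53$.

Cutting off in $s$ gives a Hamiltonian map taking $U(\kappa'+E)$ onto $U(\kappa'+H)$. Finally, $U(\kappa'+E)\subset U(\kappa+\mathbf t+19\eta)$. Apply (2.1) to functions compactly supported in the two domains, and let $\eta\to0$. ∎

## 4. Rigidity of toric measures

**Theorem 4.1.** *For each $N$ there is $C_N$ such that every measure on $Q$ of mass at most one satisfying (M0)–(M4) has $\rho([0,a]^n)\le C_Na^N$. The constant does not depend on the $\varepsilon$ in (M0).*

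### 4.1 Diagonals

*We show that $\rho$ cannot concentrate on coarse lattices.*

If $I_1<I_2\le\varepsilon$, inverse shears reduce every other coordinate to at most $I_2$. So $\{I_1<I_2\le\varepsilon\}$ is null by (M0). By (M2),
$$\rho\{I_1,I_2\le\varepsilon/2\}\le\rho\{I_1\le\varepsilon/2<I_2\le\varepsilon\}=0.\tag{4.1}$$

Now push $\rho$ forward to the first four coordinates, which we call $(y,w_1,w_2,w_3)$. Properties (M1)–(M4) and (4.1) persist. Put
$$G(\ell)=\rho\big([0,\ell]\times[0,50]^3\big).$$
Throughout, $\ell$ is smaller than a universal constant, and implied constants do not depend on $\rho$ or $\ell$. By (M2), for $s_i\le50$,
$$\rho\{y\le\ell,\ w_i\le s_i\}\lesssim s_1s_2s_3\,G(\ell).\tag{4.2}$$

**Lemma 4.2.** *For $\ell\le s\le50$, the sets*
$$\{y\le\ell,\ y<w_1=w_2=w_3\le s\},\qquad\{y\le\ell,\ w_3\le\ell,\ y<w_1=w_2\le s\}$$
*have measure $\lesssim\ell^2s\,G(3\ell)$. They are null if $14\ell\le\varepsilon$.*

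*Proof.* The part with $w_1\le7\ell$ is covered by (4.2). On the rest, one shear replaces $w_2$ by $2w_1-y$. The image lies in $[0,\ell]\times W$, where $W$ is defined by
$$7\ell<w_1\le s,\qquad2w_1-\ell\le w_2\le2w_1,$$
together with $w_3=w_1$ in the first case and $w_3\le\ell$ in the second.

By (M2), $\rho([0,\ell]\times W)\le\rho((2\ell,3\ell]\times W)$. On the latter set, two inverse shears subtract $2(w_1-y)$ from $w_2$. This produces a set $W'$ of the same measure on which
$$y\le3\ell,\qquad w_1\le s,\qquad0<w_2-y\le3\ell .$$

In the second case, apply (4.2) to $W'$. In the first case, adding multiples of $w_2-y$ to $w_3=w_1$ spreads each point of $W'$ over $\gtrsim1/\ell$ positions in $\{y<w_3\le50\}$. Distinct points give disjoint sets of positions. So $\rho(W')/\ell\lesssim s\ell\,G(3\ell)$ by (4.2).

The last assertion follows from (4.1). ∎

### 4.2 Equidistribution

*At small values of $y$, the measure is Lebesgue measure in $w$ with a uniform correction on the three faces.*

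For $f$ smooth on $[0,\infty)^3$ and supported in $[0,50)^3$, let $\partial f$ be the sum of its integrals over the faces $\{w_i=0\}$.

**Lemma 4.3.** *There is a measure $\sigma$ on $[0,1]$, vanishing near $0$, with $\sigma[0,\ell]\asymp G(\ell)$ and the following property. For each Borel $h$ supported in $[0,\ell]$ with $|h|\le1$, there is a number $\beta(h)=O(\ell\,G(3\ell))$ such that, for all $f$,*
$$\int h(y)f(w)\,d\rho=\sigma(h)\int f+\beta(h)\,\partial f+O_f\big(\ell^{3/2}G(3\ell)\big).$$

*Proof.* We sort points by the number of indices with $w_i\le y$. Those with at least two such indices have mass $\lesssim\ell^2G(\ell)$ by (4.2), and can be ignored. Write $\xi_i=w_i-y$. For fixed $y$, (M3) says that $\rho$ is invariant under $\xi_i\mapsto\xi_i+\xi_j$ when $\xi_i,\xi_j>0$.

*Step 1: all $\xi_i>0$.* First restrict to those $\xi$ not proportional to a rational vector, and condition on $y$ and on $\xi_3\le50$. The conditional measure is $\xi_3$-periodic in $\xi_1$ and $\xi_2$. It therefore descends to a finite $SL(2,\mathbb Z)$-invariant measure on $(\mathbb R/\xi_3\mathbb Z)^2$.

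This measure has no atoms, because torsion points were removed and all other orbits are infinite. Its Fourier coefficients are constant on the $SL(2,\mathbb Z)$-orbits in $\mathbb Z^2\setminus0$, each of which has positive density. By Wiener's lemma they vanish, so it is a multiple of Haar measure. (This classification is well known; see [Bur].) Permuting the indices, we conclude that this part of $\rho$ has the form $\lambda(dy)\,d\xi$ on $\xi\in(0,50]^3$.

The remaining points are $\xi=\delta v$, with $\delta>0$ and $v$ a primitive vector of positive integers. The subtractive Euclidean algorithm reduces $v$ to $(1,1,1)$. So for every $v$ they carry the same measure $m$ in the variables $(y,\delta)$, which we restrict to $y+\delta\le50$.

Put $Z_p=\sum_j\mu(j)j^{-p}$, where $\mu$ is the Möbius function. Let $\sigma$ be the sum of $\lambda$ and the $y$-marginal of $Z_3\delta^{-3}m$. The number of $v$ giving a point in $[0,50]^3$ is $\asymp\delta^{-3}$. The region where some $\xi_i\le0$ has mass $\lesssim\ell G(\ell)$. Hence $\sigma[0,\ell]\asymp G(\ell)$. By (4.1) and Lemma 4.2, $\sigma$ vanishes near $0$.

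*Step 2: exactly one $\xi_i\le0$.* By symmetry take $i=3$. This region has mass $\lesssim\ell G(\ell)$, so we may replace $f$ by $f(w_1,w_2,0)$ and project out $w_3$.

By (M2), the projection is dominated by that of $\rho|_{\{\ell<w_3\le2\ell\}}$. So, by Step 1, its part with $\xi_1/\xi_2$ irrational is absolutely continuous with respect to $\lambda(dy)\,d\xi_1d\xi_2$. For fixed $y$, the density is invariant under the Euclidean map, which subtracts the smaller coordinate from the larger. Iterating that map extends the density to an invariant function on the whole quadrant. The Euclidean map is ergodic for Lebesgue measure [MN], so the density depends only on $y$.

Thus the irrational part is $\lambda'(dy)\,d\xi_1d\xi_2$. As in Step 1, the rational part is described by a single measure $m'$ in $(y,\delta)$. Moreover,
$$\lambda'[0,\ell]+\int_{y\le\ell}\delta^{-2}dm'\lesssim\ell G(\ell).$$

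*Step 3: lattice sums.* For $\alpha\in\{\frac32,2\}$ we have
$$\int_{y\le\ell}\delta^{-\alpha}\,d(m+m')\lesssim\ell^{3-\alpha}G(3\ell).\tag{4.3}$$
For $\delta\le\ell$ this follows from the bounds on $\int\delta^{-3}dm$ and $\int\delta^{-2}dm'$. For $\delta>\ell$, sum Lemma 4.2 over dyadic $s\ge\ell$, using $\sum s^{-\alpha}\ell^2s\lesssim\ell^{3-\alpha}$.

For $g$ like $f$, the trapezoidal rule gives
$$\sum_{v\in\mathbb Z_{>0}^3}g(\delta v)=\delta^{-3}\int g-\tfrac12\delta^{-2}\partial g+O(\delta^{-3/2}).$$
This holds for all $\delta>0$, since the sum is empty when $\delta>50$. Möbius inversion gives
$$\sum_{v\text{ primitive}}g(\delta v)=Z_3\delta^{-3}\int g-\tfrac12Z_2\delta^{-2}\partial g+O(\delta^{-3/2}).$$
In two variables the corresponding sum is $Z_2\delta^{-2}\int g+O(\delta^{-3/2})$.

Apply these formulas to $g(\xi)=f(y+\xi_1,y+\xi_2,y+\xi_3)$ and to its analogue on a face. Here $\int g=\int f-y\,\partial f+O(\ell^2)$, and the face integrals change by $O(\ell)$. By (4.3), the errors total $O(\ell^{3/2}G(3\ell))$. This proves the formula with
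$$\beta(h)=-\int yh\,d\sigma-\frac{Z_2}2\int h\,\delta^{-2}dm+\int h\,d\lambda'+Z_2\int h\,\delta^{-2}dm' ,$$
and the bound on $\beta(h)$ follows from (4.3). ∎

### 4.3 Failure of the Weyl law

*We apply (M4) with one small disc and two large ones, and average over scales.*

*Proof of Theorem 4.1.* Take $L_1=\ell$ in (M4). Average over independent $L_2,L_3\in[\frac12,1]$ and $\kappa_1,\kappa_2\in[10,20]$ with fixed smooth densities, the $\kappa_i$ having the same law. Define
$$\Theta(u)=\mathbb P(\kappa_1>u),\qquad \Theta_2(u)=\mathbb P(\kappa_1+\kappa_2>u),\qquad V=\mathbb E[L_2L_3].$$
Let $\chi$ be the indicator function of $\{w_1<L_2,\ w_2<L_3\}$. Put $T=t_{L_2}(w_1)+t_{L_3}(w_2)$ and $R=r_{L_2}(w_1)+r_{L_3}(w_2)$.

The averaged inequality says that the $\rho$-integral over $\{y<\ell\}$ of
$$\mathbb E\,\chi\Big[\Theta(w_3+T+t_\ell)+\Theta(w_3-R+T-r_\ell+t_\ell)-\Theta_2(w_3-T-t_\ell)\Big]$$
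is non-positive. Here $t_\ell=t_\ell(y)$ and $r_\ell=r_\ell(y)$ are $O(\ell)$. By Taylor's formula, the integrand equals
$$f-t_\ell\,g_1+(r_\ell-t_\ell)\,g_2-t_\ell\,g_3+O(\ell^2).$$
The functions $f,g_i$ of $w$ are smooth, independent of $\ell$, and supported in $[0,50)^3$. They satisfy $\int g_i=V$, and
$$f=\mathbb E\,\chi\big[\Theta(w_3+T)+\Theta(w_3-R+T)-\Theta_2(w_3-T)\big].$$

Set
$$q_L(x)=r_L-3t_L=-\frac{3x^2}{2L}+2x-\frac L2 ,$$
so that $\int_0^Lq_L=0$ and $q_L(0)=-L/2$. We have
$$\int f\,dw_3=\mathbb E\,\chi\,[q_{L_2}(w_1)+q_{L_3}(w_2)].$$
Hence $\int f=0$, and each of the faces $w_1=0$ and $w_2=0$ contributes $-V/2$ to $\partial f$. On the face $w_3=0$ we have $f=\mathbb E\chi$, which contributes $V$. So $\partial f=0$ as well.

Lemma 4.3 now gives a universal constant $C'$ with
$$\int_{y<\ell}q_\ell(y)\,d\sigma(y)\le C'\ell^{3/2}\,\sigma[0,3\ell].\tag{4.4}$$

Fix $N>1$. Direct integration gives
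$$\int_y^\infty q_\ell(y)\,\ell^{-N-2}\,d\ell=b_N\,y^{-N},\qquad b_N=\frac{N-1}{N(N+1)(N+2)}>0 .$$
The integral $X=\int_{y<\ell_1}y^{-N}d\sigma$ is finite, because $\sigma$ vanishes near $0$. Multiply (4.4) by $\ell^{-N-2}$ and integrate over $(0,\ell_1)$. Since $|q_\ell|\le\ell/2$ and $\sigma[0,3\ell_1]\lesssim1$, we obtain
$$b_NX\le C''\big(\ell_1^{1/2}X+\ell_1^{-N}\big),$$
where $C''$ depends only on $N$.

For $\ell_1$ small in terms of $N$, the first term on the right can be absorbed. So $X$ is bounded in terms of $N$ alone. Therefore $G(a)\lesssim\sigma[0,a]\le Xa^N$ for $a<\ell_1$. For larger $a$, the bound follows from $\rho(Q)\le1$. ∎

*Proof of Theorem 1.1.* It suffices to treat small $a$. Choose $h_0\in C_c^\infty(Q)$ with values in $[0,1]$, equal to one on $[0,a]^n$ and supported in $[0,2a]^n$. Let $\rho$ be the associated measure. Then
$$\zeta(\pm H)\le\max|H|\cdot\rho(h_0)\le C_N(2a)^N\max|H| .$$
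Since $-\zeta(H)\le\zeta(-H)$, the first assertion follows.

For the second, let $-H_0$ be a bump function of height one supported in $B(a)$ and equal to one on $B(a/2)$. Its average is at least a fixed multiple of $a^n$. Take $N=n+1$ and $a$ small. ∎

## 5. Symmetric product orbifolds

Give $\mathrm{Sym}^k(M)$ the almost complex structure induced by $J$. A permutation with $j$ cycles has age $n(k-j)/2$. So for $n\ge2$, the fundamental class of every non-trivial sector has Chen–Ruan degree at least two. This is the only way in which the dimension hypothesis enters.

### 5.1 Valuations of idempotents

*We estimate the quantum Euler class of Abrams [Abr] using a weight that combines degree and valuation.*

*Proof of Proposition 1.3.* Give $uT^b$, with $u$ homogeneous, the weight $b+\deg(u)/2C$. Let $\mathrm{wt}$ of a sum be the least weight of its terms.

By the dimension formula [MSS1, §2.3], a contribution to $u*v$ from curves of class $A$, with bulk insertions of degrees $d_i\ge2$, has degree
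$$\deg u+\deg v-2c_1(A)+\sum(d_i-2)\ \ge\ \deg u+\deg v-2C\omega(A).$$
Its coefficient has valuation at least $\omega(A)$. Hence $\mathrm{wt}(u*v)\ge\mathrm{wt}(u)+\mathrm{wt}(v)$.

The Euler class is $\mathcal E=\sum\pm u_i*u^i$, where $u_i,u^i$ are dual homogeneous bases for the Poincaré pairing $(\cdot,\cdot)$. Since $\deg u_i+\deg u^i=2nk$, we have $\mathrm{wt}(\mathcal E)\ge nk/C$.

The line spanned by $e$ is an orthogonal factor of this Frobenius algebra, so $\mathcal E*e=e/(e,e)$. Comparing weights gives $\operatorname{val}(e,e)\le-nk/C$. Finally, $(e,e)=(e,1)$ has valuation at least $\operatorname{val}(e)$. ∎

### 5.2 Hamiltonians supported in small balls

*We bound the action of the image of the unit under the PSS map.*

We use two features of the construction in [MSS1].

* For a non-degenerate Hamiltonian, $c_k(1,\cdot)$ is at most the largest action of a term of the cycle $\mathrm{PSS}(1)$.
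* This cycle is a virtual count of orbifold Floer planes with bulk points. A term can occur only if a compactified moduli space of virtual dimension zero is non-empty.

*Proof of Theorem 1.2.* Write $\bar H$ for the Hamiltonian generating the inverse flow. Sub-additivity gives
$$-c_k(1,\bar H)\le c_k(x,H)-c_k(x,0)\le c_k(1,H).$$
So it suffices to prove $c_k(1,H)\le2ka$. By monotonicity we may take $H=h(s)$, where $s=\sum I_j$ and $h$ is convex, non-increasing and zero for $s\ge a$.

*A non-negative form.* Choose $J$ standard and $\nu=0$ on a ball $B(R)$. There $\omega=d(s\alpha)$, with $\alpha$ the standard contact form on the sphere. Let $g$ be non-decreasing, zero for $s\le R/2$, and equal to $s$ near $R$. Replacing $s\alpha$ by $g(s)\alpha$ gives a form $\omega'$ cohomologous to $\omega$.

For $a\le a_0:=\min(R/4,\,n/C)$, the closed form
$$\Omega=\omega'-\frac an\,\nu$$
vanishes on $B(R/2)$ and is non-negative on $J$-complex lines.

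*Orbits.* Let $\gamma$ be an $m$-periodic orbit of $H$ at level $s$, capped inside the ball, and put $\lambda=-mh'(s)$. Constant orbits outside the ball have $\lambda=0$. By convexity, the action of $\gamma$ is
$$m\big(h(s)-sh'(s)\big)\le a\lambda .$$
Its mean index is $2n\lambda$, where the Conley–Zehnder index $\mu$ is normalized so that a $C^2$-small maximum has $\mu=n$.

Let $H_i\to H$ be non-degenerate perturbations. The orbits of $H_i$ of period at most $k$, with the nearby cappings, therefore satisfy
$$\mathcal A(\gamma)\le\frac a{2n}\big(\mu(\gamma)+n\big)+o(1).\tag{5.1}$$

*Index.* An orbifold plane with $p$ bulk points corresponds to a map $v:\Sigma\to M$, where $\Sigma$ is a $k$-fold branched cover of the plane with $\chi(\Sigma)\le k-p$. It is asymptotic to at most $k$ orbits $\gamma_j$. Closing it up with their cappings gives a class $A\in H_2(M)$.

The orbifold deformation operator is the Cauchy–Riemann operator of $v$, and each bulk point adds two parameters. So virtual dimension zero requires
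$$0\le n\chi(\Sigma)+2c_1(A)-\sum\mu(\gamma_j)+2p\le nk+2c_1(A)-\sum\mu(\gamma_j),$$
where the second inequality uses $n\ge2$. Bulk insertions only lower the action. By (5.1), the corresponding term of $\mathrm{PSS}(1)$ has action at most
$$\sum\mathcal A(\gamma_j)-\omega(A)\le ka-\Omega(A)+o(1).\tag{5.2}$$

*Positivity.* Suppose that $c_k(1,H)>2ka$. For large $i$ we then have curves $v_i$, of classes $A_i$, whose terms have action greater than $2ka$. Their energies are bounded. So are their numbers of bulk points, since each lowers the action by a definite amount.

Apply Gromov–Floer compactness. Along a subsequence, the domains split into boundedly many pieces of two kinds.

* On pieces of the first kind, the maps converge to solutions of the limiting equation or to bubbles. These limits are $J$-holomorphic wherever $\Omega\ne0$, so they contribute non-negatively to $\int v_i^*\Omega$.
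* The other pieces are necks, on which every loop is close to an orbit of $H$ or to a point. Each such loop either lies where $\Omega=0$ or is short. By Stokes' theorem, the necks and the cappings contribute arbitrarily little.

Hence $\liminf\Omega(A_i)\ge0$. Then (5.2) bounds the actions by $ka+o(1)$, a contradiction. ∎
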